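# A polynomial-time approximation scheme for eviction under stochastic address traces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bilardi and Versaci gave an optimal fixed-capacity eviction policy for the LRU stack model and asked for fixed-capacity policies for general hidden Markov traces. The best known polynomial-time guarantee, even when the requests themselves form a Markov chain, is twice the optimal online miss rate. We achieve the factor 1+ε in polynomial time for every fixed ε>0. The result holds for all hidden Markov reference models and, over a finite horizon, for every request process whose future can be sampled. We also prove that exact optimization is NP-hard.

## 1. Introduction

### The problem

There are $n$ pages and a cache of capacity $k<n$. A *source* is a Markov chain $z_1,z_2,\dots$ on a countable state space, possibly terminating. Each state is labelled by a page, and the label $a_t$ of $z_t$ is the request at time $t$.

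A *policy* $X$ starts from a given $k$-set $X_0$ and observes the states online. If $a_t\notin X_{t-1}$, it *misses*: it loads $a_t$ and evicts one page. Policies may be randomized and history dependent. Write $\mathrm{miss}(X)$ for the total number of misses and $\mathrm{miss}_T(X)$ for the number up to time $T$. Let
$$\mathrm{OPT}_T=\min_X \mathbb E\,\mathrm{miss}_T(X)$$
be the optimal **online** cost.

An explicitly given finite source is the *Hidden Markov Reference Model* (HMRM) of Bilardi and Versaci [1]. The special case in which the states are the pages is *Markov paging*.

### Previous results

Bilardi and Versaci [1] give an efficiently computable policy with optimal long-run miss rate for one family of sources, the LRU stack model. This builds on work of Wood, Fernandez and Lang. For general HMRMs they treat only a relaxation that constrains the *average* occupancy. They leave open the fixed-capacity problem for general HMRMs, and the finite-horizon problem for general stack distributions.

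For Markov paging, Karlin, Phillips and Raghavan [2] gave an exponential-time exact algorithm and a polynomial-time constant-factor approximation. Lund, Phillips and Reingold [3] obtained the factor 4 with the *dominating distribution* rule. It applies to any source for which one can compute the probability that one page is requested before another. Pabbaraju and Vakilian [4] improved its guarantee to **2**, and Vakilian [5] showed that this analysis is tight.

Coester and Tudose [6] obtain near-optimal policies in time polynomial in the number $\binom nk$ of cache configurations. Their November 2026 paper records 2 as the best polynomial-time ratio.

### New results

We access the source by sampling. A *skip query* $(z,P)$ runs the chain from $z$ and returns the first later state whose label lies in the page set $P$, or "never" if there is none. We count arithmetic operations and draws from explicit finite rational distributions as operations.

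**Theorem 1.** For every $\varepsilon\in(0,1]$ there is a randomized policy $R$ of capacity exactly $k$ such that, for every source, initial cache and $T$,
$$\mathbb E\,\mathrm{miss}_T(R)\le(1+\varepsilon)\,\mathrm{OPT}_T+O(k/\varepsilon^3).$$
The additive term is zero if the source always terminates within $T$ requests. The policy uses $(n/\varepsilon)^{O(\varepsilon^{-25})}$ operations and skip queries per request.

**Corollary 2.** Fix $\varepsilon>0$.

- **(a)** For every HMRM with rational transition probabilities, a long-run miss rate within $1+\varepsilon$ of optimal is achievable at fixed capacity. The time per request is polynomial in the size of the model.
- **(b)** Suppose the next observation of a request process can be sampled in polynomial time given the observed history. Then, for any given horizon $T$, expected cost at most $(1+\varepsilon)\mathrm{OPT}_T$ is achievable in time polynomial in $n$, $T$ and the size of the model.

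*Proof.* In (a), the law of a skip query is a hitting distribution of a finite chain, so it is found by solving a linear system. In (b), take the observed history as the state and terminate after $T$ requests. A skip query then takes at most $T$ samples. ∎

Part (a) needs no mixing assumption. Part (b) covers the LRU stack model with any stack distribution. It also covers hidden Markov sources whose state is not observed, by forward filtering; there $\mathrm{OPT}_T$ ranges over policies that see only the requests.

**Theorem 3.** For explicitly given irreducible HMRMs, it is NP-hard to compute $\mathrm{OPT}_T$ (with $T$ in unary) or the optimal long-run miss rate. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, the running time in Corollary 2(b) cannot be made polynomial in $1/\varepsilon$ as well.

The exponent in Theorem 1 is not optimized, and the algorithm is not meant to be practical.

### Method and credit

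Section 3 solves a relaxation in which extra cache slots can be bought at a constant price. It treats the missing pages as separate agents and coordinates them with a *constant* number of price updates. The key observation is that a small number of extra slots lets any policy spread each eviction over many pages.

Section 4 removes the extra slots. It cuts the trace into random blocks that are long enough for restarts to be cheap, and short enough that each extra slot can be emulated at constant cost.

We use several known ideas:

- relaxing the capacity to decompose the problem [1];
- dominating distributions [3];
- purchasable cache slots [7];
- sparse sampling [8];
- virtual queues with a quadratic potential [9];
- running a bounded number of gradient steps by nested simulation, which Cetin et al. [10] use to obtain additive error $\varepsilon T$ for sparse packing problems.

The versions we need are proved below.

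## 2. Tools

For $k$-sets, $\mathrm{dist}(S,S')=|S\setminus S'|$ is a metric. All procedures use fresh private randomness. Conditioning on their past therefore does not change the law of the source's future given its current state.

A policy $Y$ *follows* $X$ if, at each miss at a time $t$, it evicts a page outside $X_t$. Such a page exists because $a_t\in X_t\setminus Y_{t-1}$.

**Lemma 4.** If $Y$ follows $X$, then $\mathrm{miss}(Y)\le \mathrm{miss}(X)+\mathrm{dist}(X_0,Y_0)$ on every trace.

*Proof.* Let $X$ move first. A miss of $X$ raises the distance by at most 1, and a miss of $Y$ lowers it by 1. ∎

We need a constant-factor baseline. We use a sampled version of the rule of [3], analysed by the classical exchange argument.

**Lemma 5.** There is a policy $B$ with $\mathbb E\,\mathrm{miss}_T(B)\le3\,\mathrm{OPT}_T$ for all $T$. Its evictions depend only on the current state and cache, and each takes $\mathrm{poly}(k)$ operations and skip queries.

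*Proof.* At a miss, for distinct cached pages $p,q$, let $\alpha(p,q)$ be the probability that $p$ is requested again before any request to $q$. Put $\alpha(p,p)=0$. Since $\alpha(p,q)+\alpha(q,p)\le1$, every distribution $\nu$ has $\nu^{\mathsf T}\alpha\nu\le1/2$. By the minimax theorem, some distribution $\pi$ has $\max_q\sum_p\pi(p)\alpha(p,q)\le1/2$.

Policy $B$ estimates $\alpha$ by sampling, with expected maximum error at most $1/12$. It evicts a page drawn from the minimax distribution of the estimated matrix. For each cached $q$, the evicted page $p$ then satisfies $\mathbb E\,\alpha(p,q)\le2/3$.

Let $W(p)$ be the optimal expected number of further misses up to time $T$ after evicting $p$. We claim that
$$W(p)\le W(q)+\alpha(p,q).$$
Let $X$ be optimal after evicting $q$. After evicting $p$, copy the evictions of $X$ until $p$ or $q$ is requested. If $X$ evicts $p$ during this time, evict $q$ instead; the caches then coincide.

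If the caches still differ when $p$ or $q$ is requested, follow $X$ from then on. If $p$ comes first, Lemma 4 bounds the loss by 1. If $q$ comes first, $X$ misses and we do not, and the distance is then at most 1, so there is no loss. This proves the claim.

Telescoping the Bellman equation shows that $\mathbb E\,\mathrm{miss}_T(B)-\mathrm{OPT}_T$ is the expected sum of $W(p)-\min_qW(q)$ over the misses of $B$ up to time $T$. This is at most $\frac23\mathbb E\,\mathrm{miss}_T(B)$. ∎

**Lemma 6 (sparse sampling, after [8]).** Consider a Markov decision problem that stops after at most $h$ decisions. Each state has at most $a$ actions and a nonempty polytope of *permitted* action distributions, given by $O(a)$ inequalities. An action produces a cost in $[0,\kappa]$, where $\kappa\ge1$, and a next state. Suppose this pair can be sampled.

For $0<\delta\le1/2$, there is a strategy that is within $\delta$ of optimal from every state and uses $(ah\kappa/\delta)^{O(h)}$ samples and operations per decision.

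*Proof.* Estimate the optimal action values recursively. For each action, average $\nu$ independent copies of "cost plus estimated value of the next state". Estimate the value of a state by minimizing over its permitted distributions. This minimization is 1-Lipschitz in the maximum norm.

Let $\xi_j$ be the supremum, over states with at most $j$ decisions left, of the expected maximum error in the action values. Each estimate has bias at most $\xi_{j-1}$ and standard deviation at most $h\kappa/\sqrt\nu$. Hence $\xi_j\le\xi_{j-1}+ah\kappa/\sqrt\nu$, with $\xi_0=0$.

Acting greedily on fresh estimates loses at most $2\xi_h$ per decision, and so at most $2ah^3\kappa/\sqrt\nu$ in total. Take $\nu=\lceil(2ah^3\kappa/\delta)^2\rceil$. ∎

By backward induction, the optimal value also bounds from below the cost of any strategy that uses additional past information, provided this information does not change the transition law.

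**Monitors.** A *monitor* is a randomized online procedure whose memory determines a set of watched pages. It is activated only by requests to watched pages. It then sees the source state and updates its memory. A finite list of monitors, each able to read the earlier ones, is again a monitor.

Suppose a monitor has at most $w$ activations. From any source state and memory, we can simulate it up to the next request to a specified page, or to the end of the trace. This takes at most $w+1$ skip queries and $w$ activations, however many requests elapse.

## 3. A cache that can buy slots

In this section the source runs together with a *halting monitor*. This monitor has at most $w\ge1$ activations and may end the trace just before a request is served. All policies may read its memory.

A *soft cache* is a sequence of sets $A_t$, chosen online, with $|A_0|=k$ and $a_t\in A_t\subseteq A_{t-1}\cup\{a_t\}$. It misses when $a_t\notin A_{t-1}$. Its *excess* is
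$$e(A)=\max_{t\ge0}|A_t|-k.$$

Let $L\ge1$ and $1/\delta\ge8$ be integers, and put
$$H=L/\delta,\qquad \eta=\delta/H^3,\qquad K=8H^2/\eta,\qquad d=32H^2.$$

**Proposition 7.** There is a soft cache $A$, with a deterministically bounded number of misses, such that every capacity-$k$ policy $O$ with $O_0=A_0$ satisfies
$$\mathbb E[\mathrm{miss}(A)+L\,e(A)]\le(1+8\delta)\,\mathbb E\,\mathrm{miss}(O).$$
Per request, $A$ uses $w(nK)^{O(HK)}$ operations, skip queries and simulated activations of the halting monitor.

Fix $O$ and put $c=\mathbb E\,\mathrm{miss}(O)$, which we may assume finite. The algorithm will not depend on $O$.

### 3.1 Holes

Let $U_t=A_0\cup\{a_1,\dots,a_t\}$ and $n_t=|U_t|-k$. The final value $n_\infty$ is at most $\mathrm{miss}(O)$.

Each page of $U_t$ has a current *interval*. It starts at the page's latest request, or at time 0, and lasts until its next request or the end of the trace.

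In a *hole system*, one hole is born each time $n_t$ increases, and it immediately makes a *move*. A move at time $t$ costs 1 and has one of two forms:

- The hole *retires* permanently, at an additional cost $L$.
- The hole *occupies* the current interval of a page in $U_t\setminus\{a_t\}$. It moves again when that page is next requested.

Several holes may occupy the same interval. We impose two rules:

1. The $H$-th move of a hole must be a retirement.
2. Conditional on the past, a move at time $t$ chooses each page with probability at most $H/n_t$.

Let $y_J$ be the total number of holes that occupy interval $J$.

**Lemma 8.** There is an online hole system with $y_J\le1$ for all $J$ and expected cost at most $(1+2\delta)c$.

*Proof.* First ignore rule 1. Maintain a buffer $Z_t\subseteq U_t\setminus O_t$ of size $\lfloor n_t/H\rfloor$, with one hole on each page of $U_t\setminus(O_t\cup Z_t)$ and none elsewhere. When $O$ misses, add the page it evicts to the buffer. Then:

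- If $a_t$ is in the buffer, remove it. No hole moves.
- If a hole is born and $H$ divides $n_t$, retire that hole.
- Otherwise exactly one hole must move. Send it to a uniformly random page of the buffer, and remove that page from the buffer.

The random choice is among $\lfloor n_t/H\rfloor+1$ pages, so rule 2 holds. An occupied page cannot return to the buffer before it is requested, so $y_J\le1$. There are at most $\mathrm{miss}(O)$ moves and at most $n_\infty/H$ retirements.

To enforce rule 1, run this system internally, replace each hole's $H$-th move by a retirement, and omit its later moves. This adds at most $\mathrm{miss}(O)/H$ retirements. The cost is at most $(1+2L/H)\,\mathrm{miss}(O)$. ∎

**Lemma 9.** Every hole system satisfies $\mathbb E\sum_J\binom{y_J}2\le H^3c$.

*Proof.* Order simultaneous moves by birth time. A move at time $t$ is preceded by at most $Hn_t$ moves. By rule 2, the expected number of holes already on the interval it chooses is at most $Hn_t\cdot H/n_t=H^2$. The expected number of moves is at most $H\,\mathbb En_\infty\le Hc$. ∎

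### 3.2 A constant number of price updates

We run $K$ hole systems simultaneously on the same trace. At each request they act in the order $1,\dots,K$. Let $\mathrm{cost}^i$ and $y^i_J$ be the total cost and the loads of system $i$. Define
$$Q^0_J=0,\qquad Q^i_J=(Q^{i-1}_J+y^i_J-1)_+ .$$
Each hole of system $i$ separately tries to minimize its own expected cost plus a toll $\eta Q^{i-1}_J$ for every interval $J$ it occupies.

The toll depends on the future, but it can be sampled. Precisely, the hole faces a Markov decision problem with at most $H$ decisions. Its state consists of:

- the source state and $U_t$;
- the memories of the halting monitor and of systems $1,\dots,i-1$;
- the number of moves the hole has made.

Inductively, each earlier system is a monitor with at most $nH$ activations, since it need only watch occupied pages and pages outside $U_t$. To sample the result of occupying $J$, simulate these monitors until $J$ ends. This reveals $y^1_J,\dots,y^{i-1}_J$, hence the toll, and also the next state.

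Each hole uses the strategy of Lemma 6, with the permitted distributions given by rules 1 and 2. Thus all $K$ systems run online.

Births occur at the same times in every hole system. Each hole of Lemma 8 therefore plays a permitted strategy in the same decision problem as the corresponding hole of system $i$. The holes of Lemma 8 pay each toll at most once in total. Summing over births, and using $\mathbb En_\infty\le c$ for the sampling loss, gives
$$\mathbb E\Big[\mathrm{cost}^i+\eta\sum_JQ^{i-1}_Jy^i_J\Big]\le(1+3\delta)c+\eta\,\mathbb E\sum_JQ^{i-1}_J.\tag{1}$$
All these sums are bounded, since there are at most $KnH$ moves in all.

Put $\Phi^i=\sum_J\binom{Q^i_J+1}2$. For integers $Q,y\ge0$,
$$\binom{(Q+y-1)_++1}2=\binom{Q+y}2=\binom{Q+1}2+Q(y-1)+\binom y2.$$
Together with (1), Lemma 9 and $\eta H^3=\delta$, this gives
$$\mathbb E[\mathrm{cost}^i+\eta(\Phi^i-\Phi^{i-1})]\le(1+4\delta)c.$$
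Let $\mu$ and $\rho$ be the numbers of moves and of retirements, averaged over the $K$ systems. Averaging over $i$ yields
$$\mathbb E[\mu+L\rho]+\frac\eta K\,\mathbb E\Phi^K\le(1+4\delta)c\le2c.\tag{2}$$

Put $Y_J=\sum_iy^i_J$ and define the *overload*
$$v=\sum_J(Y_J/K-1)_+.$$
At most $\mu$ intervals have $Y_J>K$. Also $Y_J-K\le Q^K_J$ and $\sum_J(Q^K_J)^2\le2\Phi^K$. By Cauchy–Schwarz and (2),
$$\mathbb Ev\le\frac1K\sqrt{\mathbb E\mu\cdot2\,\mathbb E\Phi^K}\le c\sqrt{\frac8{K\eta}}=\frac cH.\tag{3}$$

### 3.3 Rounding

Let $Y_J(t)$ count the holes of all systems that have occupied $J$ by time $t$. Give each interval an independent threshold, uniform on $\{1,\dots,K\}$. The hole systems do not see the thresholds.

The soft cache $A'$ loads pages on request. It evicts the page of $J$ when $Y_J(t)$ reaches the threshold of $J$.

Condition on the entire run of the source, the halting monitor and the hole systems. Write $\mathbb E'$ for expectation over the thresholds. Interval $J$ is evicted by time $t$ with probability $\min\{1,Y_J(t)/K\}$.

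Let $E_t$ count the intervals evicted by time $t$. Let $F_t$ count those among them that a request has ended by time $t$. Then
$$\mathrm{miss}(A')=n_\infty+F_\infty,\qquad |A'_t|-k=n_t-E_t+F_t.$$

Every move is caused by a birth or by a request ending an occupied interval, and each such event causes one move per hole involved. So $\mathbb E'\mathrm{miss}(A')\le\mu$.

Every hole that has not retired occupies a current interval, so the sum of $Y_J(t)/K$ over current intervals is at least $n_t-\rho$. Truncating its terms at 1 loses at most $v$. Hence, for all $t$,
$$\mathbb E'|A'_t|-k\le\rho+v.$$

Both $E_t$ and $F_t$ have the form $G_t=\sum_J\mathbf 1[\sigma_J\le t]$, for finitely many independent times $\sigma_J\in\mathbb N\cup\{\infty\}$. The final value $G_\infty$ has mean at most $\mu$. Symmetrization with independent uniform signs $\chi_J$ gives
$$\mathbb E'\sup_t|G_t-\mathbb E'G_t|\le2\,\mathbb E'\mathbb E_\chi\sup_t\Big|\sum_J\chi_J\mathbf 1[\sigma_J\le t]\Big|\le4\,\mathbb E'\sqrt{G_\infty}\le4\sqrt\mu.$$
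For the middle step, fix the $\sigma_J$, sort the finite ones, and apply Doob's $L^2$ inequality to the resulting random walk.

Therefore $\mathbb E'e(A')\le\rho+v+8\sqrt\mu$. By (2), (3) and the inequality $8L\sqrt{2c}\le\delta c+32L^2/\delta=\delta c+\delta d$,
$$\mathbb E[\mathrm{miss}(A')+L\,e(A')]\le(1+6\delta)c+\delta d.\tag{4}$$
This holds from every initial source state, monitor memory and cache.

### 3.4 Removing the additive constant

Consider the following decision problem, which begins at the first miss. The first $d$ misses are served by ordinary evictions, at cost 1 each. After the $d$-th, start $A'$ from the current state and cache, and add $\mathrm{miss}(A')+Le(A')$ to the cost of that last decision. This cost is at most $KnH+Ln$ and can be sampled by simulation. Let $A$ play the strategy of Lemma 6 for this problem.

One available strategy copies $O$ for the first $d$ misses. Apply (4) conditionally to the continuation of $O$, and then Markov's inequality. The expected cost of this strategy is at most
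$$(1+6\delta)c+\delta d\,\Pr[\mathrm{miss}(O)\ge d]\le(1+7\delta)c.$$
Sparse sampling loses at most $\delta\Pr[\mathrm{miss}(O)\ge1]\le\delta c$. This proves the inequality of Proposition 7.

For the running time, let $\Gamma_i$ bound the work of simulating the halting monitor and systems $1,\dots,i$ to the end. Then $\Gamma_0\le w\,n^{O(1)}$, and Lemma 6 gives $\Gamma_i\le(nK)^{O(H)}\Gamma_{i-1}$. The last step multiplies the work by $(nK)^{O(d)}$, and $d\le HK$. ∎

## 4. Enforcing the capacity: proof of Theorem 1

Set
$$\delta=1/\lceil103/\varepsilon\rceil,\qquad\gamma=\delta^2,\qquad M=\delta^{-3},\qquad L=3M.$$
We run the baseline $B$ of Lemma 5 in the background, from the given initial cache. No policy misses before $B$ first does.

### 4.1 Epochs

The first *epoch* starts at the first miss of $B$. In general, an epoch starts at a time $\tau$ when a miss of $B$ has been revealed but not yet served. Put $S=B_{\tau-1}$.

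For $0\le i\le k$, let the window $I_i$ consist of the requests from $\tau$ up to, but excluding, the $(i+1)$-st miss of $B$ at or after $\tau$. If there is no such miss, $I_i$ is the rest of the trace and is called *final*. Thus $I_0$ is empty. For $q\in S$ let
$$f_i(q)=\Pr[\,q\text{ is requested in }I_i,\text{ or }I_i\text{ is final}\mid z_\tau,S\,].$$

Compute estimates $\hat f_i(q)$ by simulating $B$, with $\hat f_0=0$. Call them *accurate* if all errors are at most $\gamma$. By Hoeffding's inequality, $\mathrm{poly}(k/\gamma)$ simulations make them accurate with probability at least $1-\gamma/k$. Define
$$C_i=\{q\in S:\hat f_i(q)\le2\gamma\},\qquad m=\min\{i\ge1:|C_i|<i/\gamma\}\le k.$$
The epoch is $I_m$. Unless it is final, the next epoch starts at the miss that ends it.

Put $s=|C_{m-1}|$, so that $s\ge\max\{1,(m-1)/\gamma\}$. The $k-s$ pages of $S\setminus C_{m-1}$ are *protected*, and all other pages are unprotected.

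The *first part* of the epoch is the longest prefix of $I_{m-1}$ that requests at most $\delta s$ distinct unprotected pages. The rest of the epoch is the *second part*. The part to which a request belongs is known when it arrives.

**Lemma 10.** Let $N$ and $N'$ count the misses of $B$ in the epoch and in its second part. For any policy $X$, let $N_X$ count its misses in the epoch, and let $D=\mathrm{dist}(S,X_{\tau-1})$. Conditional on everything before the estimates are drawn,
$$\gamma D\le\mathbb E[\,3N+N_X+D\,\mathbf 1_{\text{epoch is final}}\,],\tag{5}$$
$$\mathbb E(N'-1)_+\le9\delta\,\mathbb EN.\tag{6}$$

*Proof.* Always $1\le N\le m\le k$. First condition also on accurate estimates. Since $C_{m-1}$ is nonempty, $I_{m-1}$ is final with probability at most $3\gamma\le1/2$. If it is not final, then $N=m$. So $m\le2\,\mathbb EN$.

At least $D-m/\gamma$ pages of $S\setminus X_{\tau-1}$ lie outside $C_m$, and each of them has $f_m>\gamma$. Every page of $S\setminus X_{\tau-1}$ requested in the epoch causes a miss of $X$. Hence
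$$\gamma D-m\le\sum_{q\in S\setminus X_{\tau-1}}f_m(q)\le\mathbb E[N_X+D\,\mathbf 1_{\text{epoch is final}}].$$
This is (5) with $2N$ in place of $3N$.

The window $I_{m-1}$ requests at most $m-1\le\gamma s$ distinct pages outside $S$. In expectation it requests at most $3\gamma s$ distinct pages of $C_{m-1}$. By Markov's inequality, the first part is all of $I_{m-1}$ with probability at least $1-4\delta$, and in that case $N'\le1$. Therefore
$$\mathbb E(N'-1)_+\le4\delta m\le8\delta\,\mathbb EN.$$

Inaccurate estimates contribute at most $\gamma^2$ to the left side of (5), and at most $\gamma$ to the left side of (6). Since $N\ge1$, the stated bounds follow. ∎

### 4.2 Blocks and the policy $R$

We group consecutive epochs into *blocks*. The first epoch starts a block. At the start of each later epoch, toss a coin with heads probability $1/M$. Start a new block if it shows heads, or if the current block already contains at least $kM$ misses of $B$.

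A block contains at most $k(M+1)$ misses of $B$. The baseline and the epoch and block rules watch only the pages outside the baseline's cache. They therefore form a halting monitor for the block, with $O(kM)$ activations.

At the start of each block, start a new soft cache $A$ from Proposition 7, initialized to the current cache of $R$. At each request, $B$ and $A$ move before $R$. If $R$ misses at time $t$, it acts as follows.

1. If $R_{t-1}\not\subseteq A_t$, it evicts a page of $R_{t-1}\setminus A_t$.
2. Otherwise it *drops* a page.
   - In the first part of an epoch, it evicts a uniformly random page among those in $R_{t-1}$ that are unprotected and not yet requested in this epoch.
   - In the second part, it evicts a page of $R_{t-1}\setminus B_t$.

These choices exist. In the first part there are at least $s-\delta s>0$ candidates. In the second part, $a_t\in B_t\setminus R_{t-1}$.

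Since $H=O(\delta^{-4})$ and $K=O(\delta^{-21})$, the work per request is $(n/\varepsilon)^{O(\varepsilon^{-25})}$.

### 4.3 Analysis

Fix $T$. Let $O$ be optimal for horizon $T$ up to time $T$, and let it follow $B$ afterwards.

Call a block *counted* if it starts by time $T$. Let $b,o,r$ be the expected numbers of misses of $B,O,R$ in the counted blocks, each taken in full. Then $\mathbb E\,\mathrm{miss}_T(R)\le r$. Lemmas 4 and 5 give
$$b\le3\,\mathrm{OPT}_T+\Delta,\qquad o\le\mathrm{OPT}_T+\Delta,\tag{7}$$
with $\Delta=k(M+2)$. If the source always terminates within $T$ requests, we may take $\Delta=0$.

Put
$$\Psi=\mathbb E\sum_{\text{counted blocks}}\big(\mathrm{miss}(A)+L\,e(A)\big).$$

**The cost of drops.** A miss of $R$ is either a miss of $A$ or a request to a page of $A_{t-1}\setminus R_{t-1}$. Call the latter an *extra miss*.

Let $e_j$ be the largest value of $|A_t|-k$ from the start of the block containing epoch $j$ to the end of that epoch. The set $A_t\setminus R_t$ is empty at the start of a block and gains pages only by drops. Immediately after a drop, $R_t\subseteq A_t$. So $|A_t\setminus R_t|\le e_j$ at the start of epoch $j$ and throughout it.

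The extra misses of epoch $j$ are of three kinds.

- *The page was dropped before the current part began.* There are at most $e_j$ such misses in each of the two parts.

- *The page was dropped and requested within the second part.* It was outside the baseline's cache when dropped, so this request is also a miss of $B$. There are at most $N'$ such misses, and none if $e_j=0$. In either case there are at most $e_j+(N'-1)_+$.

- *The page was dropped and requested within the first part.* The trace, $B$ and the epochs do not depend on the random choices of $R$. Condition on them and on everything before the drop. Suppose $u$ distinct unprotected pages have been requested in the epoch so far. The drop has at least $s-u$ candidates, and at most $\delta s-u$ of them are requested later in the first part. So it causes such a miss with probability at most $(\delta s-u)/(s-u)\le\delta$.

Each miss of the third kind is the first request to its page in the epoch. Each epoch therefore has a bounded number of extra misses, and $r<\infty$.

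Every drop occurs at a miss of $R$. Summing over the epochs of the counted blocks and using (6), the expected number of extra misses is at most
$$3\,\mathbb E\sum_je_j+9\delta b+\delta r.$$

Regard the coin after epoch $j$ as tossed even if that epoch is final. It is independent of $e_j$ and of whether the epoch lies in a counted block. On heads, epoch $j$ is the last of its block and $e_j=e(A)$. Hence
$$\mathbb E\sum_je_j\le M\,\mathbb E\sum_{\text{counted blocks}}e(A).$$
Since $L=3M$, we obtain
$$r\le\Psi+9\delta b+\delta r.\tag{8}$$

**The cost of restarts.** In each counted block, condition on the past and apply Proposition 7. As the comparison policy, take the one that starts from the cache of $R$ and follows $O$. By Lemma 4,
$$\Psi\le(1+8\delta)(o+\Sigma),\tag{9}$$
where $\Sigma$ is the expected sum of $\mathrm{dist}(O,R)$ over the starts of the counted blocks.

For $X\in\{O,R\}$, let $x\in\{o,r\}$ be its expected cost. Let $\Sigma_X$ be the expected sum of $\mathrm{dist}(B,X)$ over all epoch starts up to time $T$. At most one epoch is final, and the distance at its start is at most the number of earlier misses of $B$ and $X$ together. Summing (5) gives
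$$\gamma\,\Sigma_X\le3b+x+(b+x)=4b+2x.$$

The coin at the start of an epoch is independent of the caches at that moment. By the triangle inequality, blocks started by heads contribute at most
$$(\Sigma_O+\Sigma_R)/M\le\delta(8b+2o+2r)$$
to $\Sigma$. The first block contributes nothing. Every other block follows one with at least $kM$ misses of $B$ and contributes at most $k$, for a total of at most $b/M\le\delta b$. Thus
$$\Sigma\le\delta(9b+2o+2r).\tag{10}$$

**Conclusion.** Combining (8), (9) and (10) with $1+8\delta\le2$ gives
$$r\le(1+12\delta)o+27\delta b+5\delta r.$$
By (7),
$$(1-5\delta)\,r\le(1+93\delta)\,\mathrm{OPT}_T+(1+39\delta)\Delta.$$
Since $\delta\le\varepsilon/103\le1/103$, it follows that $r\le(1+\varepsilon)\mathrm{OPT}_T+2\Delta$. This proves Theorem 1. ∎

## 5. Hardness: proof of Theorem 3

We reduce from Vertex Cover. Let $(V,E)$ be a graph with $E\ne\emptyset$, and let $1\le h\le|V|$. The pages are the vertices and $h$ dummies $d_1,\dots,d_h$. The capacity is $k=|V|$ and the initial cache is $V$.

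The source repeats *rounds* of three stages. Each stage requests a set of pages in a fixed order, and repeats this $4h+2$ times. The sets are:

1. $\{d_1,\dots,d_h\}$;
2. $(V\setminus\{u,v\})\cup\{d_1\}$, where the edge $uv$ is drawn uniformly at the start of this stage;
3. $V$.

The state records the position in the round and, during stage 2, the edge. This is an irreducible HMRM of polynomial size.

**Suppose there is a vertex cover $S$ of size $h$.** Evict $S$ in stage 1. Stage 2 then has at most $h-1$ misses, which we serve by evicting dummies other than $d_1$. Evict the remaining dummies in stage 3. The round costs $2h$ and ends with cache $V$.

**Suppose there is no such cover.** Consider any policy in a round that starts with cache $V$. Let $S$ be the set of $h$ vertices absent at the first moment of stage 1 when all dummies are cached. If there is no such moment, let $S$ be a fixed $h$-set. In either case $S$ is independent of $uv$.

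If some stage has no miss-free repetition, the round costs at least $4h+2$. Otherwise every dummy and every vertex of $S$ causes a miss. Moreover, one of $u,v$ is absent during a miss-free repetition of stage 2, and it causes a miss in stage 3. So in all cases the round costs at least
$$2h+\mathbf 1[u,v\notin S].$$
The expectation of this quantity is at least $2h+1/|E|$.

A round that does not end with cache $V$ has a miss in every repetition of stage 3, so it costs at least $4h+2$. Charge $2h+1$ of these misses to the next round. Every round, whatever its initial cache, is then charged at least $2h+1/|E|$ in expectation. This proves both NP-hardness claims.

Finally, take $T$ to be the length of one round and $\varepsilon=1/(4h|E|)$. A $(1+\varepsilon)$-optimal policy has expected cost at most $2h+1/(2|E|)$ if the cover exists, and at least $2h+1/|E|$ otherwise. Polynomially many simulations distinguish the two cases. A running time polynomial in $1/\varepsilon$ would therefore put Vertex Cover in BPP. ∎
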